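\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}

\begin{document}

\title{Non-uniqueness for the cubic nonlinear Schr\"odinger equation on the sphere below the regularity $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the cubic nonlinear Schr\"odinger equation on $S^2$ is ill-posed in the sense of Hadamard in $H^s$ for every $s<1/4$. For a dense set of data, a single datum has a continuum of solutions on arbitrarily short time intervals, each of them a strong limit of smooth solutions. Hence the exponent $1/4$ of Burq, G\'erard and Tzvetkov, and not the scaling exponent $0$, is the threshold for the existence of a continuous flow.
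\end{abstract}

\section{Introduction}

This paper concerns the initial value problem
\begin{equation}\label{NLS}
\left\{\begin{array}{l}
i\partial_tu+\Delta u=|u|^2u,\\
u(0,x)=u_0(x),
\end{array}\right.
\end{equation}
for a complex valued function $u(t,x)$, where $x$ ranges over the unit sphere $S^2\subset\mathbb R^3$. Smooth data give unique global smooth solutions \cite{BG}. Our results hold for the focusing equation as well (Remark \ref{focusing}).

On $\mathbb R^2$ the problem is locally well-posed in $H^s$ down to the scaling exponent $s=0$, by T. Cazenave and F. Weissler \cite{CW}. On $\mathbb T^2$, J. Bourgain \cite{Bo} obtained the range $s>0$.

On $S^2$, N. Burq, P. G\'erard and N. Tzvetkov \cite{BGT2} proved local well-posedness for $s>1/4$. H. Takaoka \cite{Ta} treated the exponent $s=1/4$ in the modulation type space $B^{1/4}$ defined below. For $0\le s<1/4$ the flow map is not uniformly continuous on bounded sets \cite{BGT1}; see V. Banica \cite{Ba} for a refinement and \cite{QSZZ} for other powers. The examples are multiples of $(x_1+ix_2)^n$, whose phase rotates at a rate that is sensitive to the amplitude.

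These examples exclude a solution by iteration. They leave open the possibility of a continuous flow for some $0<s<1/4$, as one has for quasilinear equations. Indeed, N. Burq, N. Camps, C. Sun and N. Tzvetkov \cite{BCST} showed by a quasilinear scheme that, for Gaussian data of any positive regularity, the solutions with truncated data converge almost surely. We show that no deterministic theory of this kind exists for any $s<1/4$.

\begin{notation}
We write $X\lesssim Y$ or $X=O(Y)$ for $|X|\le CY$, and $\langle x\rangle=(1+x^2)^{1/2}$. The norm and the inner product of $L^2(S^2)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. Let $\cH_n$ be the space of spherical harmonics of degree $n$, with its usual orthonormal basis $Y_n^m$, $|m|\le n$, and let $P_n$ be the projection onto $\cH_n$. On this space $-\Delta=\mu_n^2=n(n+1)$. We put
\[
\|u\|_{H^s}^2=\sum_n\langle\mu_n\rangle^{2s}\|P_nu\|^2,\qquad
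\|u\|_{B^s}=\sum_n\langle\mu_n\rangle^{s}\|P_nu\|,
\]
so that $B^s\hookrightarrow H^s$. For dyadic $N\ge1$, let $u_N=\sum_{N\le n+1<2N}P_nu$.
\end{notation}

Our main result is the following.

\begin{theorem}\label{main}
Let $0\le s<1/4$ and $f\in C^\infty(S^2)$. There is $T=T(f)>0$ such that every neighborhood of $f$ in $B^s$ contains a datum $u_0$ with the following property. For every $T'\in(0,T]$, the problem \eqref{NLS} has distributional solutions
\[
u^\vartheta\in C([0,T];H^s)\cap L^4([0,T]\times S^2),\qquad0\le\vartheta<2\pi,
\]
all with datum $u_0$, such that
\begin{itemize}
\item[(a)] each $u^\vartheta$ is the limit in $C([0,T];H^s)\cap L^4([0,T]\times S^2)$ of smooth solutions whose data converge to $u_0$ in $B^s$;
\item[(b)] for some $t_*\in(0,T']$ we have $u^\vartheta(t_*)\ne e^{i\alpha}u^{\vartheta'}(t_*)$ whenever $\vartheta\ne\vartheta'$ and $\alpha\in\mathbb R$.
\end{itemize}
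\end{theorem}

\begin{corollary}\label{cor}
Let $s<1/4$ and $T>0$, and let $U$ be a nonempty open subset of $H^s$ or of $B^s$. The solution map, defined on $U\cap C^\infty$, has no continuous extension $U\to C([0,T];\mathcal D'(S^2))$.
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(i)] With \cite{BGT2}, this identifies $1/4$ as the threshold for well-posedness in the sense of Hadamard. It also shows that the exponent in \cite{Ta} cannot be lowered. We do not consider the space $H^{1/4}$ itself.
\item[(ii)] The solutions conserve mass, and there is no norm inflation along the approximating sequences. By (b), a renormalization by a time dependent phase does not restore uniqueness.
\item[(iii)] On the circle, non-unique generalized solutions were constructed by M. Christ \cite{Ch} in negative Sobolev spaces; see also Q. Peng \cite{Pe}. Non-uniqueness with property (a) cannot occur on the circle, by the $L^2$ theory of \cite{Bo}.
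\end{itemize}
\end{remark}

We describe the mechanism. The datum is $f$ plus a lacunary sum of harmonics $Y_{n_j}^{n_j-2}$, which we call beams. They concentrate on the equator, and their transverse profile is the second Hermite function. That profile is known to be unstable for the weakly nonlinear Gross--Pitaevskii equation; the eigenvalues in \eqref{eig} appear, up to normalization, in \cite{CKP}. Below the regularity $1/4$ the growth rates $\kappa_j$ of the beams may satisfy $\sum\kappa_j^{-1}<\infty$. We show that when one beam leaves its equilibrium, the change in its density triggers the beam below it. A perturbation at arbitrarily high frequency thus reaches a fixed frequency in bounded time. We know little about a beam after it has left the linear regime. To deal with this we take consecutive growth rates nearly equal, so that the linear stage dominates the transfer. A winding number then gives the continuum of solutions.

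The idea that errors can descend from infinite frequency in finite time goes back to E. Lorenz \cite{Lo}. Inverse cascades also underlie \cite{Ch} and the non-uniqueness results \cite{Pa,CP} for fluid equations. The role of the resonant potential $\sum_k|P_ku|^2$ on $S^2$ is brought out in \cite{BCLST,BCST}.

The plan is as follows. Section 2 contains the function spaces and the estimates for products of spherical harmonics. In section 3 we prove energy estimates slightly below $s=1/4$ and reduce \eqref{NLS} to a resonant system. In section 4 we follow the instability through this system. Theorem \ref{main} is proved in section 5.

\section{Function spaces and estimates for spherical harmonics}

We fix $\theta=10^{-3}$ and $b=1/2-\theta$. The letter $\varepsilon$ denotes an arbitrarily small positive exponent.

\begin{definition}
For $c\in\mathbb R$, the Bourgain space $X^c$ is given by the norm
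\[
\|u\|_{X^c}^2=\sum_n\int_{\mathbb R}\langle\tau+\mu_n^2\rangle^{2c}\|\widehat{P_nu}(\tau)\|^2\,d\tau .
\]
\end{definition}

Since $b<1/2$, multiplication by the characteristic function $1_I$ of a time interval is uniformly bounded on $X^{\pm b}$. If $(i\partial_t+\Delta)u=F$ on $I$, $|I|\le1$ and $t_0\in I$, then
\begin{equation}\label{lin}
\|1_Iu\|_{X^b}\lesssim|I|^\theta\big(\|u(t_0)\|+\|1_IF\|_{X^{-b}}\big).
\end{equation}
This follows from $\|1_I\|_{H^b}\lesssim|I|^\theta$ and the standard Duhamel estimate \cite[Lemma 2.1]{GTV}.

We use the Clebsch--Gordan decomposition, which was applied to bilinear estimates on $S^3$ in \cite{DZZ}. Let $\Pi_p$, $|n-l|\le p\le n+l$, be the projection of $\cH_n\otimes\cH_l$ onto its irreducible component of dimension $2p+1$. The product formula \cite[\S34.3]{DLMF} states that, for $g,g'\in\cH_n$ and $h,h'\in\cH_l$,
\begin{equation}\label{gaunt}
\big(P_p(gh),P_p(g'h')\big)=G_p\,\big(\Pi_p(g\otimes h),g'\otimes h'\big).
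\end{equation}
Here $G_p=0$ if $n+l+p$ is odd, while for $n+l+p=2k$
\[
G_p=\frac{(2n+1)(2l+1)}{4\pi(2k+1)}\,\frac{w_{k-n}w_{k-l}w_{k-p}}{w_k},\qquad
w_k=4^{-k}\binom{2k}k\sim\langle k\rangle^{-1/2}.
\]
Let $d_p$ be the distance from $p$ to $\{|n-l|,n+l\}$. If $l\le n$ and $p\ge n/4$, then $k-l\sim k\sim n$ and $(k-n)+(k-p)=l$. Therefore
\begin{equation}\label{G}
G_p\lesssim\langle\min(n,l)\rangle^{1/2}\langle d_p\rangle^{-1/2}\qquad\text{if }p\ge\max(n,l)/4 .
\end{equation}

Let $L=(L_1,L_2,L_3)=-ix\times\nabla$ and $L_\pm=L_1\pm iL_2$. For $\mathbf n=(n_1,\dots,n_4)$ we denote the decreasing rearrangement by $n_1^*\ge\dots\ge n_4^*$, and we set
\[
D=\min_{\pm}|n_1\pm n_2\pm n_3\pm n_4|,\quad
\Omega=\mu_{n_1}^2-\mu_{n_2}^2+\mu_{n_3}^2-\mu_{n_4}^2,\quad
\Gamma=1+D+|\Omega| .
\]
Without the factor involving $D$, the next lemma is the bilinear estimate of \cite{BGT2}.

\begin{lemma}\label{quad}
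If $g_i\in\cH_{n_i}$, then
\[
\Big|\int_{S^2}g_1g_2g_3g_4\Big|\lesssim\langle n_3^*\rangle^{1/4}\langle n_4^*\rangle^{1/4}\langle D\rangle^{-1/4}\prod_{i=1}^4\|g_i\| .
\]
\end{lemma}

\begin{proof}
Let $n_1\ge\dots\ge n_4$; we may assume that $n_1$ is large. Suppose that, for some $a\in\{2,3,4\}$, the product $g_1g_a$ contains only degrees $p\ge n_1/4$. Expand it, and the product of the other two factors, in $p$. For each $p$ the two distances $d_p$ add up to at least $D$. So \eqref{gaunt}, \eqref{G} and the Cauchy--Schwarz inequality give the claim. This applies with $a=4$ if $n_4\le n_1/2$.

In the remaining case, let $S=\sum_{a=1}^31_{\{|L_a|\ge n_1/2\}}$ on $\cH_{n_1}$. From $n_1^2\le\sum L_a^2\le\frac34n_1^2+n_1^2S$ we get $S\ge1/4$. Writing $g_1=S(S^{-1}g_1)$ and rotating, we may assume that $g_1$ contains only orders $|m|\ge n_1/2$. Split each $g_i$ into $O(1)$ pieces whose orders lie in intervals of length $n_1/24$. Four pieces contribute only if they contain orders with $\sum m_i=0$. Then $\sum_{a=2}^4(m_1+m_a)=2m_1$, so $|m_1+m_a|\ge n_1/3$ for some $a$. All orders in the product of these two pieces have modulus at least $n_1/4$. Hence all its degrees are at least $n_1/4$, and the first case applies.
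\end{proof}

For an operator $W$ on $\cH_n$, $n\ge1$, we put $|W|_1=n^{-1/2}\max_a\|[L_a,W]\|$.

\begin{lemma}\label{comm}
Let $\max(n,l)\ge2\min(n,l)\ge2$, $h,h'\in\cH_l$ and $W=P_nh\overline{h'}P_n$. Then
\[
|W|_1\lesssim n^{-1/2}\min(n,l)\|h\|\|h'\| .
\]
\end{lemma}

\begin{proof}
Put $N=\max(n,l)$, $M=\min(n,l)$, $L'=L\otimes1$, $L''=1\otimes L$ and $\mathcal G=\sum G_p\Pi_p$. By \eqref{gaunt}, $(Wg,g')=(\mathcal G(g\otimes h),g'\otimes h')$. So it suffices to prove $\|[L_a',\mathcal G]\|\lesssim M$. Since $L'$ transforms as a vector, it changes $p$ by at most one, and
\[
[L'_a,\mathcal G]=\sum_{|p-p'|=1}(G_p-G_{p'})\Pi_{p'}L_a'\Pi_p .
\]
The operator $Q=L'\cdot L''$ equals $q_p=(\mu_p^2-\mu_n^2-\mu_l^2)/2$ on the range of $\Pi_p$. The commutation relations give
\[
[Q,L'_a]=\pm i(L'\times L'')_a,\qquad\sum_a(L'\times L'')_a^2=\mu_n^2\mu_l^2-Q^2-Q .
\]
The last expression equals $NM(N+M)$ for $p=N+M$, and $M(N+1)(N-M+1)$ for $p=N-M$. As $|q_p|\lesssim NM$ and $q_{p+1}-q_p=p+1\sim N$, it is $O(N^2M\langle d_p\rangle)$ for every $p$. From $(q_{p'}-q_p)\Pi_{p'}L'_a\Pi_p=\Pi_{p'}[Q,L_a']\Pi_p$ we obtain $\|\Pi_{p\pm1}L_a'\Pi_p\|\lesssim(M\langle d_p\rangle)^{1/2}$. Now use \eqref{G} and orthogonality in $p$.
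\end{proof}

On $\cH_n$ let $K=n-L_3\ge0$ and $\|g\|_*=\|(1+K)^{1/2}g\|$. Let $e_k=e_k^n=\pm Y_n^{n-k}$, so that $Ke_k=ke_k$. The signs are fixed in \eqref{herm}.

\begin{lemma}\label{Kform}
Every operator $W$ on $\cH_n$ satisfies
\[
|([W,K]g,g')|\lesssim|W|_1\|g\|_*\|g'\|_*,\qquad|(We_{k+1},e_{k+1})-(We_k,e_k)|\lesssim|W|_1 .
\]
\end{lemma}

\begin{proof}
We have $(2n+1)K=L_-L_++K^2$. Hence $\|L_+g\|+\|Kg\|\lesssim n^{1/2}\|g\|_*$ and
\[
(2n+1)[W,K]=[W,L_-]L_++L_-[W,L_+]+[W,K]K+K[W,K] .
\]
Each commutator on the right has norm $O(n^{1/2}|W|_1)$, which gives the first bound. For the second, evaluate $([W,L_+]e_{k+1},e_k)$ and use $\|L_+e_{k+1}\|^2=(k+1)(2n-k)\ge n$.
\end{proof}

\begin{lemma}\label{pair}
If $n_1,\dots,n_4\le N$, then after exchanging $n_1$ and $n_3$ if necessary,
\[
|n_1-n_4|+|n_2-n_3|\lesssim(N\Gamma)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $\{p,r\}=\{|n_1\pm n_3|\}$ and $\{p',r'\}=\{|n_2\pm n_4|\}$ with $|p-p'|=D$. Since $p^2+r^2-p'^2-r'^2=2\Omega+O(N)$, we have $|r-r'|^2\le|r^2-r'^2|\lesssim N\Gamma$. Finally $\{n_1,n_3\}=\{|p\pm r|/2\}$ and $\{n_2,n_4\}=\{|p'\pm r'|/2\}$.
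\end{proof}

\begin{lemma}\label{master}
If $u_i$ contains only degrees with $n+1\sim N_i$, then
\[
\sum_{\mathbf n}\Gamma^\theta\Big|\int_{\mathbb R\times S^2}P_{n_1}u_1\overline{P_{n_2}u_2}P_{n_3}u_3\overline{P_{n_4}u_4}\Big|
\lesssim(N_1^*)^\varepsilon(N_3^*N_4^*)^{1/4}\prod_{i=1}^4\|u_i\|_{X^{b-\theta}} .
\]
The left side vanishes unless $N_1^*\sim N_2^*$.
\end{lemma}

\begin{proof}
The last statement follows by comparing degrees. Restrict $u_i$ to dyadic modulations $\langle\tau+\mu_n^2\rangle\sim M_i$ and let $M=\max M_i$, so that $|\Omega|\lesssim M$. Define scalar functions by $\widehat{a_{i,n}}(\tau)=\|\widehat{P_nu_i}(\tau)\|$. By Plancherel's theorem and Lemma \ref{quad}, each integral is $O((N_3^*N_4^*)^{1/4}\langle D\rangle^{-1/4}I_{\mathbf n})$, where
\[
I_{\mathbf n}=\int_{\mathbb R}a_{1,n_1}\overline{a_{2,n_2}}a_{3,n_3}\overline{a_{4,n_4}}\,dt\ge0 .
\]
We use the two estimates
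\[
\Big\|\sum_na_{i,n}\Big\|_{L^4(\mathbb R)}\lesssim N_i^\varepsilon M_i^{1/2}\|u_i\|_{X^0},\qquad
\Big\|\sum_na_{i,n}e^{\pm inx}\Big\|_{L^4(\mathbb R\times\mathbb T)}\lesssim M_i^{3/8}\|u_i\|_{X^0}.
\]
For $M_i=1$ the first holds because an integer has $O(N_i^\varepsilon)$ representations $\mu_n^2+\mu_{n'}^2$ with $n,n'\lesssim N_i$. The general case follows by summing over unit intervals of modulation. The second is Bourgain's $L^4$ estimate \cite{Bo}, after a translation $x\mapsto x\pm t$.

The first estimate controls the sum of all $I_{\mathbf n}$. The second controls the sum over $n_1\pm n_2\pm n_3\pm n_4=d$, for fixed signs and fixed $d$. Thus, for dyadic $D_0$,
\[
\sum_{\langle D\rangle\sim D_0}I_{\mathbf n}\lesssim(N_1^*)^\varepsilon\min(1,D_0M^{-1/8})\prod M_i^{1/2}\|u_i\|_{X^0}.
\]
Bound the minimum by $D_0^{1/8}M^{-1/64}$ and multiply by $(MD_0)^\theta D_0^{-1/4}$. The result is $\lesssim(N_1^*)^\varepsilon D_0^{\theta-1/8}M^{9\theta-1/64}\prod\|u_i\|_{X^{b-\theta}}$, which is summable in $D_0$ and the $M_i$.
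\end{proof}

Because of the absolute values, Lemma \ref{master} applies to the sum over any set of quadruples.

\section{Energy estimates and reduction to the resonant system}

Fix $\beta=10^{-10}$ and $\gamma=1/20$. We first need a priori bounds just below the regularity $1/4$. We use time intervals that depend on the frequency, in the manner of \cite{KT}.

\begin{theorem}\label{apriori}
Let $R\ge1$ and $\frac14-\frac{\theta\beta}4\le s_0\le\frac14$. There is $T=T(R)\in(0,1]$ such that every smooth solution with $\|u_N(0)\|\le RN^{-s_0}$ for all $N$ satisfies, for $t\in[0,T]$ and intervals $I\subset[0,T]$,
\begin{align}
\|u_N(t)\|&\lesssim RN^{-s_0},\label{ap1}\\
\|1_Iu_N\|_{X^b}&\lesssim(1+|I|N^\beta)N^{-1/4}.\label{ap2}
\end{align}
Moreover, if $0\le\chi\le1$ is supported in $n+1\sim N$ and has Lipschitz constant $O(N^{-3/4})$, then
\begin{equation}\label{flux}
\Big|\sum_n\chi(n)\big(\|P_nu(t)\|^2-\|P_nu(0)\|^2\big)\Big|\lesssim N^{-1/2-\theta/4}.
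\end{equation}
\end{theorem}

\begin{proof}
Let $x(T)$ be the supremum of $N^{1/4}\|1_Iu_N\|_{X^b}$ over all $N$ and all $I\subset[0,T]$ with $|I|\le N^{-\beta}$. Since $u$ is smooth, \eqref{lin} shows that $x$ is continuous and $x(0)=0$. Assume $x(T)\le1$. Then \eqref{ap2} follows by subdividing $I$.

By the equation and symmetrization, the sum in \eqref{flux} equals
\[
\frac12\operatorname{Im}\sum_{\mathbf n}\big(\chi(n_2)+\chi(n_4)-\chi(n_1)-\chi(n_3)\big)\int_0^t\!\!\int_{S^2}P_{n_1}u\overline{P_{n_2}u}P_{n_3}u\overline{P_{n_4}u}.
\]
Decompose dyadically. The symbol vanishes unless $N_1^*\gtrsim N$. By Lemma \ref{pair} it is
\[
\lesssim\min\big(1,N^{-3/4}(N_1^*\Gamma)^{1/2}\big)\le(N^{-3/2}N_1^*\Gamma)^\theta .
\]
Lemma \ref{master} and \eqref{ap2} give the bound $N^{-3\theta/2}\sum_{N_1^*\gtrsim N}(N_1^*)^{\theta-1/2+5\beta}$. This proves \eqref{flux}, and \eqref{ap1} follows.

Now let $|I|\le N^{-\beta}$. By duality, Lemma \ref{master} and \eqref{ap2},
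\[
\|1_I(|u|^2u)_N\|_{X^{-b}}\lesssim\sum_{N_1^*\gtrsim N}N^{1/4}(N_1^*)^{-1/2+\varepsilon}(N_1^*/N)^{3\beta}\lesssim N^{-1/4+\varepsilon}.
\]
Hence \eqref{lin} yields $N^{1/4}\|1_Iu_N\|_{X^b}\lesssim R|I|^\theta N^{\theta\beta/2}\le RT^{\theta/2}$. For small $T(R)$ this gives $x(T)\le1/2$, and we conclude by continuity.
\end{proof}

We now introduce the data. Let $q=1+\eta$ with $0<\eta<1$, and let $A\ge10$ be such that $A+A^{-1}$ is an integer. Put
\[
n_j=A^j+A^{-j}\in\mathbb N,\qquad\kappa_j=q^j,\qquad m_j=\kappa_jn_j^{-1/2},\qquad s_0=\frac14-\frac{\log q}{2\log A}.
\]
We take $A$ so large that $s_0>s$ and $s_0\ge\frac14-\frac{\theta\beta}4$. Then $m_j\le n_j^{-2s_0}$ and $\kappa_j\le n_j^{\theta\beta/2}$. Given $j_0\le J$ and unit vectors $c_j(0)\in\cH_{n_j}$, let $u$ be the smooth solution with
\begin{equation}\label{data}
u(0)=f+\sum_{j=j_0}^Jm_j^{1/2}c_j(0).
\end{equation}
Theorem \ref{apriori} applies with $R$ and $T$ depending only on $f$. Indices of beams range over $[j_0,J]$, and terms with other indices are omitted. We always take $j_0$ large in terms of $f$, $\eta$ and $A$. The symbol $o(1)$ refers to $j_0\to\infty$, uniformly in $j$, $J$ and the vectors $c_l(0)$. In the rest of this section constants may depend on $f$.

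Define the clusters $\cC_j=\{k:|k-n_j|\le n_j^{3/4}\}$. Let $P_{\cC_j}$ be the corresponding projection, and let $u^{\rm out}=u-\sum_jP_{\cC_j}u$. Apply \eqref{flux} to a dyadic cutoff, and to a dyadic cutoff multiplied by $\min(1,N^{-3/4}\min_j|n-n_j|)$. We obtain, on $[0,T]$,
\begin{equation}\label{mass}
\|P_{\cC_j}u\|^2\le2m_j,\qquad\|u_N^{\rm out}\|\lesssim N^{-1/4-\theta/8}.
\end{equation}
Interpolation with \eqref{ap2} gives
\begin{equation}\label{out}
\|1_{[0,T]}u_N^{\rm out}\|_{X^{b-\theta}}\lesssim N^{-1/4+\beta-\theta^2/4}.
\end{equation}

The beam $j$ feels the real potential
\[
V_j=\Big|\sum_{k\le n_j^\gamma}P_ku\Big|^2+\sum_{l\ne j}\ \sum_{k\in\cC_l,\ k>n_j^\gamma}|P_ku|^2 .
\]
We define $c_j(t)\in\cH_{n_j}$ by the resonant equation
\begin{equation}\label{res}
i\dot c_j=P_{n_j}\big(m_j|c_j|^2c_j+2V_jc_j\big).
\end{equation}
It preserves $\|c_j\|=1$.

\begin{theorem}\label{approx}
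For every fixed $C_*>0$ and for $0\le t\le C_*/\kappa_j$,
\[
\big\|m_j^{-1/2}P_{\cC_j}u(t)-e^{-it\mu_{n_j}^2}c_j(t)\big\|=o(1).
\]
\end{theorem}

For the proof fix $j$, and write $n=n_j$ and $w=P_{\cC_j}u$. Put
\[
\mathcal Vw=2\sum_{k\in\cC_j}P_k(V_jP_kw),\qquad
\mathcal N(w)=\sum_{\mathbf k\in\cC_j^4,\ \Gamma\le n^\gamma}P_{k_4}\big(P_{k_1}w\overline{P_{k_2}w}P_{k_3}w\big).
\]

\begin{lemma}\label{decouple}
We have $(i\partial_t+\Delta)w=\mathcal N(w)+\mathcal Vw+\mathcal E$, where
\[
\|1_{[0,T]}\mathcal E\|_{X^{-b}}\lesssim n^{-1/4-10\beta}.
\]
\end{lemma}

\begin{proof}
The term $\mathcal E$ is the sum of $P_{k_4}(P_{k_1}u\overline{P_{k_2}u}P_{k_3}u)$ over the quadruples with $k_4\in\cC_j$ that occur in neither $\mathcal N(w)$ nor $\mathcal Vw$. Duality, Lemma \ref{master} and \eqref{ap2} bound any such sum by $n^{-1/4+4\beta}$. There is a further gain in three cases:
\begin{itemize}
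\item a factor $n^{-\gamma\theta}$ if $\Gamma>n^\gamma$;
\item a factor $n^{-\gamma/3}$ if $\max k_i>n^{1+\gamma}$;
\item a factor $n^{-\gamma\theta^2/4}$, by \eqref{out}, if some $k_i>n^\gamma$ lies in no cluster.
\end{itemize}
Each gain is sufficient. So we consider a quadruple of none of these types, and show that it occurs in $\mathcal N(w)$ or $\mathcal Vw$.

By Lemma \ref{pair} we may assume that $d=k_1-k_4$ and $e=k_2-k_3$ are $O(n^{1/2+\gamma})$. Then $k_1\in\cC_j$ and
\begin{equation}\label{Om}
|d(k_1+k_4+1)-e(k_2+k_3+1)|=|\Omega|\le n^\gamma .
\end{equation}
If one of $k_2,k_3$ lies in $\cC_j$, then so does the other, and the quadruple occurs in $\mathcal N(w)$. Otherwise $k_2,k_3\le n/5$ or $k_2,k_3\ge5n$. If $d=0$, then \eqref{Om} forces $e=0$ or $k_2,k_3\le n^\gamma$, and the quadruple occurs in $\mathcal Vw$.

Suppose $d\ne0$. By \eqref{Om}, $e\ne0$, and either $|d|\le|e|/2$ or $|e|\le|d|/2$, according as $k_2,k_3$ are small or large. Since $D$ is the distance between $\{|d|,k_1+k_4\}$ and $\{|e|,k_2+k_3\}$, we get $\max(|d|,|e|)\le2D\le2n^\gamma$. By \eqref{Om} again, $k_2,k_3\gtrsim n^{1-\gamma}$. They therefore lie in a cluster $\cC_l$ with $l\ne j$ and $A^{|l-j|}\lesssim n^\gamma$, and
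\[
|dA^j-eA^l|\lesssim n^{3/4+2\gamma}.
\]
On the other hand, $A^{l-j}$ is an algebraic unit different from $\pm1$, hence irrational. So
\[
(d-eA^{l-j})(d-eA^{j-l})=d^2+e^2-de\,(A^{l-j}+A^{j-l})
\]
is a nonzero integer. This gives $|dA^j-eA^l|\gtrsim n^{1-2\gamma}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
The function $v=m_j^{1/2}e^{-it\mu_n^2}c_j$ solves $(i\partial_t+\Delta)v=\mathcal N(v)+\mathcal Vv$. Let $r=w-v$, so that $\|r(0)\|\lesssim n^{-1}$, and put
\[
h(t)=n^{1/4}\sup_{[0,t]}\|r\|+n^{-10\beta}.
\]

{\it Estimates on short intervals.} Let $I\subset[0,t]$ with $|I|\le n^{-\beta}$. For $g$ with degrees in $\cC_j$, Lemma \ref{master} and \eqref{ap2} give $\|1_I\mathcal Vg\|_{X^{-b}}\lesssim n^\varepsilon\|1_Ig\|_{X^b}$. Lemma \ref{quad} gives $\|\mathcal N(v)\|\lesssim\kappa_j^{3/2}n^{-1/4}$. Since $|I|^\theta\kappa_j^{3/2}\le1$ and $|I|^\theta n^\varepsilon$ is small, \eqref{lin} yields $\|1_Iv\|_{X^b}\lesssim n^{-1/4}$. The same bound holds for $w$, so that
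\[
\|1_I(\mathcal N(w)-\mathcal N(v))\|_{X^{-b}}\lesssim n^\varepsilon\|1_Ir\|_{X^b}.
\]
Applying \eqref{lin} to $r$ gives $\|1_Ir\|_{X^b}\lesssim n^{-1/4}h(t)$. Summing over intervals,
\begin{equation}\label{vr}
\|1_{[0,t]}v\|_{X^b}\lesssim n^{\beta-1/4},\qquad\|1_{[0,t]}r\|_{X^b}\lesssim n^{\beta-1/4}h(t).
\end{equation}

{\it Energy estimate.} Since $\mathcal V$ is self-adjoint,
\[
\frac d{dt}\|r\|^2=2\operatorname{Im}\big(\mathcal N(v+r)-\mathcal N(v)+\mathcal E,r\big).
\]
In the terms with two factors $v$ and two factors $r$, the condition $|\Omega|\le n^\gamma$ determines each of the two degrees of $r$ from the other. By Lemma \ref{quad}, these terms are $O(n^{1/2}m_j\|r\|^2)=O(\kappa_j\|r\|^2)$ at each time. For the other terms we use \eqref{vr} and Lemmas \ref{master} and \ref{decouple}. The result is
\[
h(t)^2\lesssim n^{-9\beta}h(t)+n^{5\beta}\big(h(t)^3+h(t)^4\big)+\kappa_j\int_0^th^2\,dt' .
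\]
As long as $h\le n^{-6\beta}$, Gronwall's inequality gives $h\lesssim e^{CC_*}n^{-9\beta}$. By continuity this holds up to $t=C_*/\kappa_j$. The theorem follows because $m_j\ge n^{-1/2}$.
\end{proof}

\section{Propagation of the instability}

In this section implicit constants are absolute. We choose $\eta$ small, then $A$ large in terms of $\eta$, and then $j_0$ large.

Let $\varphi$ be the longitude and $h_k$ the normalized Hermite functions. By the Gegenbauer formula for $Y_n^{n-k}$, the signs of $e_k$ can be chosen so that
\begin{equation}\label{herm}
e_k^n=\frac{n^{1/4}}{\sqrt{2\pi}}\,(1-x_3^2)^{(n-k)/2}\,p_{k,n}(\sqrt n\,x_3)\,e^{i(n-k)\varphi}.
\end{equation}
Here $p_{k,n}$ is a real polynomial with the degree and parity of $k$, and $p_{k,n}(y)\to e^{y^2/2}h_k(y)$ as $n\to\infty$.

The numbers $g_{kl}=\sqrt{2\pi}\int h_2^2h_kh_l\,dy$ are Gaussian moments:
\begin{gather*}
g_{00}=\tfrac38,\quad g_{11}=\tfrac7{16},\quad g_{22}=\tfrac{41}{64},\quad g_{33}=\tfrac{51}{128},\quad g_{44}=\tfrac{329}{1024},\\
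g_{04}=\tfrac9{64\sqrt6},\quad g_{13}=\tfrac{15}{32\sqrt6}.
\end{gather*}
For $k=0,1$ let
\[
M_k=\begin{pmatrix}2g_{kk}-g_{22}&g_{k,4-k}\\-g_{k,4-k}&g_{22}-2g_{4-k,4-k}\end{pmatrix}.
\]
Then
\begin{equation}\label{eig}
\operatorname{spec}M_0=\Big\{\frac{55\pm3\sqrt{23}\,i}{1024}\Big\},\qquad\operatorname{spec}M_1=\Big\{0,\frac5{64}\Big\}.
\end{equation}
Put $\sigma_0=3\sqrt{23}/1024$, $\sigma=(2\pi)^{-3/2}\sigma_0$ and $\mathsf M_k=-iM_k/\sigma_0$. The group $e^{x\mathsf M_1}$ is bounded, and $\mathsf M_0$ has eigenvalues $\lambda$ and $-\bar\lambda$ with $\operatorname{Re}\lambda=1$. Let $\mathbf v$ be a unit eigenvector for $\lambda$. Then $\bar{\mathbf v}$ is an eigenvector for $-\bar\lambda$. Let $\ell$ be the linear form with $\ell(\mathbf v)=1$ and $\ell(\bar{\mathbf v})=0$.

The coupling between consecutive beams will have size $\nu=A^{-3/2}$. Define
\[
\Lambda=\frac q\eta\log\frac1\nu,\qquad E_j(t)=e^{\sigma\kappa_jt-\Lambda},\qquad t_j=\frac\Lambda{\sigma\kappa_j},\qquad\partial_j=\frac1{\sigma\kappa_j}\frac d{dt}.
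\]
Then $t_j\le T$, $E_j(t_j)=1$, $\partial_jE_j=E_j$ and
\begin{equation}\label{E}
E_j=\nu E_{j+1}^{1/q}.
\end{equation}

Write $c_j=\sum_k\alpha_ke_k$ and $z_k=\alpha_k\overline{\alpha_2}$. We describe the beam $j$ by
\begin{gather*}
Z_j=(z_0,\overline{z_4}),\qquad Z_j'=(z_1,\overline{z_3}),\qquad\Theta_j=((K-2)c_j,c_j),\\
r_j=c_j-\alpha_2e_2,\qquad\rho_j=\|r_j\|_*,\qquad y_j=|Z_j|+\rho_j^2 .
\end{gather*}
The data depend on a parameter $a\in\mathbb C$ with $|a|=1$. For $j<J$ we take $c_j(0)=e_2$. We take $c_J(0)$ to be the unit vector in the span of $e_0,e_2,e_4$ with $\alpha_2$ real and close to $1$, and
\begin{equation}\label{seed}
Z_J(0)=ae^{-\lambda\Lambda}\mathbf v .
\end{equation}
Finally let $d_0=\lceil12/\eta\rceil$. The errors are collected in
\[
H_j=A^{-d_0/3}+A^{-1/2}\nu y_{j+1}+\sum_{d=2}^{d_0}(2\nu)^dy_{j+d}+A^{-1/2}\sum_{d=0}^{d_0}y_{j-d}.
\]

\begin{lemma}\label{system}
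On $[0,t_j]$ we have $y_l\lesssim1$ for $|l-j|\le d_0$, and
\begin{align}
\partial_jZ_j&=\mathsf M_0Z_j+F_j+O(\rho_j^2+H_j),\label{Z}\\
\partial_jZ_j'&=\mathsf M_1Z_j'+O(\rho_j^2+H_j^{1/2}),\qquad\partial_j\Theta_j=O(H_j^{1/2}\rho_j).\label{Z'}
\end{align}
Here $F_J=0$, and for $j<J$ the function $F_j$ is continuous in $(t,a)$ and satisfies
\begin{equation}\label{F}
F_j=q\nu\big(\mathsf SZ_{j+1}+O(\rho_{j+1}^2+A^{-1}|Z_{j+1}|)\big),
\end{equation}
where $\mathsf S$ is a fixed matrix with $\ell(\mathsf S\mathbf v)\ne0$.
\end{lemma}

\begin{proof}
Equation \eqref{res} reads
\[
i\kappa_j^{-1}\dot c_j=n_j^{-1/2}P_{n_j}(|c_j|^2c_j)+W_jc_j,\qquad W_j=2\kappa_j^{-1}P_{n_j}V_jP_{n_j}.
\]

{\it Estimate of $W_j$.} By Bernstein's inequality, the first term of $V_j$ contributes at most $C_fn_j^{3\gamma-1/2}=o(1)$ to $|W_j|_1$. By Lemma \ref{comm} and \eqref{mass}, the cluster $\cC_{j+d}$ contributes $O((2A^{-1/2})^d)$, and the cluster $\cC_{j-d}$ contributes $O(A^{-d/2})$. For $|l-j|\le d_0$ we apply Theorem \ref{approx} with $C_*=2^{d_0}\Lambda/\sigma$, together with Lemma \ref{comm}. This gives
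\begin{gather*}
W_j=\sum_{1\le|l-j|\le d_0}W_{jl}+R_j,\qquad W_{jl}=2m_l\kappa_j^{-1}P_{n_j}|c_l|^2P_{n_j},\\
|W_j|_1\lesssim A^{-1/2},\qquad|R_j|_1\le A^{-d_0/3}.
\end{gather*}
The bound on $|W_j|_1$ holds on all of $[0,T]$. The cubic term conserves angular momentum, so that
\begin{equation}\label{Theta}
\frac d{dt}\|c_j\|_*^2=\dot\Theta_j=i\kappa_j([W_j,K]c_j,c_j).
\end{equation}
By Lemma \ref{Kform} and Gronwall's inequality, $\|c_l\|_*\lesssim1$ while $\kappa_lt\le A^{1/2}$. Since $C_*\le A^{1/2}$ for large $A$, the first assertion follows.

{\it Estimate of $[W_j,K]$.} Let $\tau_j$ be the best constant in $|([W_j,K]g,g')|\le\tau_j\|g\|_*\|g'\|_*$. The function $|e_2|^2$ does not depend on $\varphi$, and the other terms of $|c_l|^2$ contain a factor $r_l$. So, by Lemmas \ref{comm} and \ref{Kform}, $W_{j,j-d}$ contributes $O(A^{-d/2}\rho_{j-d})$ to $\tau_j$.

For $l=j+d$ we integrate by parts in $\varphi$:
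\[
([W_{jl},K]g,g')=-2m_l\kappa_j^{-1}([U,K]c_l,c_l),\qquad U=P_{n_l}g\overline{g'}P_{n_l}.
\]
Now apply the same two lemmas on $\cH_{n_l}$, and use $([U,K]e_2,e_2)=0$. The contribution is $O(m_l\kappa_j^{-1}n_jn_l^{-1/2}\rho_l)$. Altogether
\[
\tau_j\lesssim A^{-d_0/3}+\sum_{d=1}^{d_0}\big((2/A)^d\rho_{j+d}+A^{-d/2}\rho_{j-d}\big),
\]
and the Cauchy--Schwarz inequality gives $\tau_j^2\lesssim H_j$. By \eqref{Theta} we have $|\partial_j\Theta_j|\lesssim\tau_j\rho_j$, as required.

{\it Linearization.} Let $k\le4$ and $g\perp e_k$. Then $(W_jg,e_k)=([W_j,K](K-k)^{-1}g,e_k)=O(\tau_j\|g\|_*)$. By Lemma \ref{Kform}, the diagonal entries of $W_j$ with $k\le4$ differ by $O(A^{-1/2})$. We expand the cubic term around $\alpha_2e_2$, using Lemma \ref{quad} for the terms of order at least two in $r_j$ and \eqref{herm} for the others. The integral in $\varphi$ couples $k$ only to $k$ and $4-k$. Since $|\alpha_2|^2=1-O(\rho_j^2)$, we find for $k=0,1,3,4$
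\begin{multline*}
i\kappa_j^{-1}\dot z_k=(2\pi)^{-3/2}\big((2g_{kk}-g_{22})z_k+g_{k,4-k}\overline{z_{4-k}}\big)+(W_je_2,e_k)\\
+O\big(A^{-1/2}(|z_k|+|z_{4-k}|)+\tau_j\rho_j+\rho_j^2\big).
\end{multline*}
For $k=1,3$ we use $(W_je_2,e_k)=O(\tau_j)$, and \eqref{Z'} follows. For $k=0,4$ the error above and the term $(R_je_2,e_k)$ are $O(\rho_j^2+H_j)$. It remains to examine $(W_{jl}e_2,e_0)$ and $\overline{(W_{jl}e_2,e_4)}$, which are the quantities
\begin{equation}\label{force}
2m_l\kappa_j^{-1}\int_{S^2}|c_l|^2\,e_{p+2}^{n_j}\overline{e_p^{n_j}},\qquad p=0,2 .
\end{equation}
From here on $\alpha_k$ and $z_k$ refer to $c_l$. Only the $e^{2i\varphi}$ component of $|c_l|^2$ enters \eqref{force}. It coincides with that of $z_0e_0\overline{e_2}+\overline{z_4}e_2\overline{e_4}+|r_l|^2$.

{\it Contribution of $l<j$.} By Lemmas \ref{comm} and \ref{Kform}, \eqref{force} is $O(A^{-(j-l)/2}y_l)$. The sum of these terms is $O(H_j)$.

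{\it Contribution of $l>j$.} The integral in \eqref{force} equals $\sum_kI_k\alpha_k\overline{\alpha_{k+2}}$, where $I_k=\int e_k^{n_l}\overline{e_{k+2}^{n_l}}e_{p+2}^{n_j}\overline{e_p^{n_j}}$. We claim that
\begin{equation}\label{Ik}
|I_k|\lesssim n_j^{3/2}n_l^{-1}(k+1).
\end{equation}
For $k>n_l/2$ this follows from $\|e_{p+2}^{n_j}\overline{e_p^{n_j}}\|_{L^\infty}\lesssim n_j^{1/2}$. For $k\le n_l/2$, use \eqref{herm} to write
\[
e_{p+2}^{n_j}\overline{e_p^{n_j}}=e^{-2i\varphi}\frac{\Psi(x_3)}{1-x_3^2},\qquad\Psi\text{ even},\quad|\Psi''|\lesssim n_j^{3/2}.
\]
Legendre functions of equal degree and distinct positive orders are orthogonal for the weight $(1-x_3^2)^{-1}$, and $\int|Y_n^m|^2(1-x_3^2)^{-1}=(2n+1)/(2m)$ for $m>0$; see \cite[\S14.17]{DLMF}. By the first fact we may replace $\Psi$ by $\Psi-\Psi(0)=O(n_j^{3/2}x_3^2)$. By the second,
\[
\int_{S^2}|e_k^n|^2\frac{x_3^2}{1-x_3^2}=\frac{2k+1}{2(n-k)}.
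\]
The Cauchy--Schwarz inequality now gives \eqref{Ik}.

Consequently, for $l=j+d$, \eqref{force} is $O((2\nu)^dy_l)$, and its terms with $k\ne0,2$ are $O((2\nu)^d\rho_l^2)$. The terms with $d\ge2$ are thus included in $H_j$. We define $F_j$ as the contribution of $d=1$ to $\partial_jZ_j$. For $d=1$ and $k=0,2$, \eqref{herm} and Taylor's formula give
\begin{align*}
\frac{2\pi I_k}{\sqrt{n_j}}&=\int(h_ph_{p+2})(y/\sqrt A)\,h_k(y)h_{k+2}(y)\,dy+o(1)\\
&=\frac{(h_ph_{p+2})''(0)\sqrt{(k+1)(k+2)}}{4A}+O(A^{-2}).
\end{align*}
This is \eqref{F}, with
\[
\mathsf S=-\frac i{4\pi\sigma}\begin{pmatrix}(h_0h_2)''(0)\\-(h_2h_4)''(0)\end{pmatrix}\begin{pmatrix}\sqrt2&\sqrt{12}\end{pmatrix}.
\]
The column is real, and it is nonzero because $h_0h_2$ is a multiple of $(2y^2-1)e^{-y^2}$. Since $\mathbf v$ and $\bar{\mathbf v}$ are independent, neither is a multiple of a real vector. So the row does not annihilate $\mathbf v$, and $\ell$ does not annihilate the column. Hence $\ell(\mathsf S\mathbf v)\ne0$.
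\end{proof}

Let $Z_j^0$ solve $\partial_jZ_j^0=\mathsf M_0Z_j^0+F_j$ with $Z_j^0(0)=Z_j(0)$, and put
\[
B_j(t)=1+\int_0^t\frac{|F_j|}{E_j}\,\sigma\kappa_j\,dt' .
\]
Since $\|e^{x\mathsf M_0}\|\lesssim e^x$ for $x\ge0$, we have $|Z_j^0|\le C_0B_jE_j$ with an absolute constant $C_0\ge1$. We first treat a single beam in its linear regime.

\begin{lemma}\label{one}
There is an absolute constant $\delta_0\in(0,1)$ with the following property. Let $1\le B\le B_*$, and let $A$ be large in terms of $\eta$ and $B_*$. Suppose that
\[
H_j\le A^{-\eta/3}E_j,\qquad B_j\le B,\qquad BE_j\le\delta_0\qquad\text{on }[0,t].
\]
Then on $[0,t]$ we have $y_j\le2C_0BE_j$ and
\begin{equation}\label{close}
|Z_j-Z_j^0|+\rho_j^2\lesssim(BE_j)^2+A^{-\eta/8}E_j .
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $j$. The bound $y\le2C_0BE$ holds strictly at time $0$, where $Z'=0$ and $\Theta=O(E^2)$. As long as it holds, we have $\rho\le1/2$, and integration of \eqref{Z'} gives
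\[
|Z'|\lesssim BE+A^{-\eta/6}E^{1/2},\qquad|\Theta|\lesssim E^2+A^{-\eta/6}B^{1/2}E .
\]
Since $k+1\le4(k-2)$ for $k\ge3$, and $|\alpha_2|^2\ge3/4$,
\[
\rho^2\le4\Theta+9(|\alpha_0|^2+|\alpha_1|^2)\lesssim|\Theta|+|Z|^2+|Z'|^2\lesssim(BE)^2+A^{-\eta/7}E .
\]
Duhamel's formula for \eqref{Z} now gives $|Z-Z^0|\lesssim(BE)^2+\Lambda A^{-\eta/7}E$. This proves \eqref{close}. It follows that $y\le(C_0+C\delta_0+CA^{-\eta/8})BE<2C_0BE$, and we conclude by continuity.
\end{proof}

The next lemma shows that no beam leaves the linear regime too early.

\begin{lemma}\label{upper}
There is $B_*=B_*(\eta)$ such that, for $A$ large, $H_j\le A^{-\eta/3}E_j$ and $B_j\le B_*$ on $[0,t_j]$ for all $j$.
\end{lemma}

\begin{proof}
We have $A^{-d_0/3}\le A^{-1}e^{-\Lambda}\le A^{-1}E_j$, and both bounds hold strictly at time $0$. Suppose that they hold on $[0,\min(t,t_j)]$ for all $j$. It suffices to show that they are then strict. By Lemmas \ref{system} and \ref{one}, on this interval
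\[
y_l\lesssim\min(1,B_*E_l)\qquad(|l-j|\le d_0).
\]
Iterating \eqref{E} gives
\[
\nu^d\min(1,E_{j+d})\le\nu^dE_{j+d}^{q^{-d}}\le
\begin{cases}E_j,&d=1,\\ \nu^{\eta/q}E_j,&d\ge2.\end{cases}
\]
Also $E_{j-d}\le E_j$. Hence $H_j\le C(\eta)B_*A^{-\eta/2}E_j<A^{-\eta/3}E_j$ for large $A$. By \eqref{F} and \eqref{E},
\[
B_j\le1+C\int_0^\infty\min(1,B_*E)E^{-1/q}\,\frac{dE}E\le1+\frac{C'}\eta B_*^{1/q},
\]
which is less than $B_*$ if $B_*$ is large in terms of $\eta$.
\end{proof}

We now show that the perturbation is passed on at every step. Put $a_j=\ell(Z_j^0(t_j))$. The $\partial_j$-derivative of $E_j^{-\lambda}\ell(Z_j^0)$ is $E_j^{-\lambda}\ell(F_j)$, and $|F_j|\lesssim\nu$. The component of $Z_j^0$ along $\bar{\mathbf v}$ is damped and vanishes initially. Therefore
\begin{equation}\label{Z0}
Z_j^0=a_jE_j^\lambda\mathbf v+O(\nu)\qquad\text{on }[0,t_j].
\end{equation}

\begin{theorem}\label{cascade}
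Let $C_1=1+2|\lambda||\mathsf S\mathbf v|/|\ell(\mathsf S\mathbf v)|$. If $\eta$ is a sufficiently small absolute constant and $A$ is large, then for all $j_0\le j\le J$ we have $|a_j|\ge1/C_1$, and the loop $a\mapsto a_j$ has winding number one about $0$.
\end{theorem}

\begin{proof}
The numbers $a_j$ and $B_j(t_j)$ depend continuously on $a$. We prove by downward induction that the winding number is one and that
\begin{equation}\label{ind}
1\le B_j(t_j)\le C_1|a_j| .
\end{equation}
For $j=J$ we have $a_J=a$ and $B_J=1$.

Assume the claim for $j+1$, and write $B=B_{j+1}(t_{j+1})\le B_*$. We use $E=E_{j+1}$ as the time variable. Let $\widetilde F(E)=F_j/(q\nu)$ for times in $[0,t_j]$, and $\widetilde F(E)=0$ for the other $E>0$. By \eqref{E},
\[
a_j=\nu^{1-\lambda}\int_0^\infty\ell(\widetilde F)E^{-\lambda/q}\frac{dE}E,\qquad
B_j(t_j)=1+\int_0^\infty|\widetilde F|E^{-1/q}\frac{dE}E .
\]
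By \eqref{F}, \eqref{close} and \eqref{Z0},
\[
\widetilde F=a_{j+1}E^\lambda\mathsf S\mathbf v+O\big((BE)^2+A^{-\eta/8}E\big)\qquad\text{for }\nu^{1/2}\le E\le\delta_0/B .
\]
For all $E$ we have $|\widetilde F|\lesssim\min(1,BE)$, and also $|a_{j+1}|\lesssim B$. Hence, for $A$ large,
\begin{multline*}
\int_0^\infty\big|\widetilde F-1_{\{E\le\delta_0/B\}}a_{j+1}E^\lambda\mathsf S\mathbf v\big|E^{-1/q}\frac{dE}E\\
\lesssim B^{1/q}+\frac{B_*\nu^{\eta/(2q)}+A^{-\eta/8}}\eta\lesssim B^{1/q}.
\end{multline*}
The constant here does not depend on $\eta$. In contrast, the integral of the main term carries a factor $1/\eta$:
\begin{align*}
\nu^{\lambda-1}a_j&=\frac{q\,\ell(\mathsf S\mathbf v)}{\lambda\eta}\Big(\frac{\delta_0}B\Big)^{\lambda\eta/q}a_{j+1}+O(B^{1/q}),\\
B_j(t_j)&=\frac{q\,|\mathsf S\mathbf v|}\eta\Big(\frac{\delta_0}B\Big)^{\eta/q}|a_{j+1}|+O(B^{1/q}).
\end{align*}
Since $|a_{j+1}|\ge B/C_1$, both main terms have modulus $\gtrsim B^{1/q}/\eta$. The relative errors are therefore $O(\eta)$. As $|\nu^{\lambda-1}|=1$, this gives \eqref{ind} for small $\eta$. The first formula also shows that $a_j/a_{j+1}$ has a continuous logarithm on $|a|=1$, so the winding number is unchanged.
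\end{proof}

\section{Proof of Theorem \ref{main}}

Fix $\eta$ as in Theorem \ref{cascade}, and let $u^{J,a}$ be the smooth solution given by \eqref{data} and \eqref{seed}. Put
\[
u_0=f+\sum_{j\ge j_0}m_j^{1/2}e_2^{n_j}.
\]
Since $m_j^{1/2}\le n_j^{-s_0}$ and $s_0>s$, the datum $u_0$ lies in a prescribed neighborhood of $f$ in $B^s$ once $j_0$ is large. Moreover $u^{J,a}(0)\to u_0$ in $B^s$ as $J\to\infty$, uniformly in $a$.

{\it Separation of the smooth solutions.} Let $0<\delta_1\le\delta_0/B_*$, and take $A$ so large that $\nu^{1/2}\le\delta_1$. Define $t_j^*\in(0,t_j]$ by $E_j(t_j^*)=\delta_1$. This time is independent of $J$ and $a$. By \eqref{close} and \eqref{Z0},
\[
|\delta_1^{-\lambda}\ell(Z_j(t_j^*))-a_j|\le C(B_*^2\delta_1+A^{-\eta/8})\le\frac1{4C_1},
\]
if we fix $\delta_1$ small and then $A$ large. With $e_k=e_k^{n_j}$, consider the functional
\[
\Phi_j(g)=m_j^{-1}\delta_1^{-\lambda}\,\ell\Big((g,e_0)\overline{(g,e_2)},\ \overline{(g,e_4)}(g,e_2)\Big).
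\]
It is continuous on $\mathcal D'(S^2)$ and invariant under $g\mapsto e^{i\alpha}g$. By Theorem \ref{approx}, for $j_0$ large,
\[
|\Phi_j(u^{J,a}(t_j^*))-a_j|\le\frac1{2C_1}\qquad(j_0\le j\le J,\ |a|=1).
\]
We now fix $j_0$, and with it $u_0$. By Theorem \ref{cascade}, the loop $a\mapsto\Phi_j(u^{J,a}(t_j^*))$ has modulus at least $1/(2C_1)$ and winding number one.

Given $T'$, choose $j\ge j_0$ with $t_*=t_j^*\le T'$. For every $\vartheta$ and every $J\ge j$ there is then $a=a(J,\vartheta)$ such that
\begin{equation}\label{ray}
\Phi_j(u^{J,a}(t_*))\in\{re^{i\vartheta}:r\ge1/(2C_1)\}.
\end{equation}

{\it Passage to the limit.} By Theorem \ref{apriori} and Lemma \ref{master}, uniformly in $J$ and $a$,
\[
\|u_N^{J,a}\|_{C([0,T];H^s)}\lesssim RN^{s-s_0},\qquad\|u_N^{J,a}\|_{L^4([0,T]\times S^2)}\lesssim N^{-1/10}.
\]
In particular the nonlinearity is bounded in $L^{4/3}([0,T]\times S^2)$. For fixed $N$, the functions $u_N^{J,a}$ take values in a finite dimensional space, and the equation shows that they are equicontinuous in time. So the family $\{u^{J,a}\}$ is precompact in $C([0,T];H^s)\cap L^4([0,T]\times S^2)$.

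Let $u^\vartheta$ be the limit of a subsequence of $u^{J,a(J,\vartheta)}$ as $J\to\infty$. The convergence in $L^4$ shows that $u^\vartheta$ solves \eqref{NLS}, and its datum is $u_0$. This proves (a). The condition \eqref{ray} is closed, so $\Phi_j(u^\vartheta(t_*))$ is nonzero and has argument $\vartheta$. This proves (b). \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The set $U$ contains a smooth function $f$. Apply Theorem \ref{main} with the exponent $\max(s,0)$. We obtain two sequences of smooth data that converge to the same point of $U$, while their solutions have different limits at a time $t_*\le T$.
\end{proof}

\begin{remark}\label{focusing}
For the focusing equation, the proof of Theorem \ref{apriori} applies on the part of $[0,T]$ where the smooth solution exists. By \eqref{flux}, its $H^{1/4+\theta/10}$ norm stays bounded there. The local theory of \cite{BGT2}, which does not depend on the sign, therefore extends it to $[0,T]$. In section 4 the matrices $M_0$, $M_1$ and $\mathsf S$ change sign. This exchanges $\mathbf v$ with $\bar{\mathbf v}$ and replaces $\lambda$ by $\bar\lambda$. The rest of the proof is the same.
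\end{remark}

\end{document}
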